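# Kähler potentials with bounded gradient and symmetric differentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a complex smooth quasi-projective variety. Let $\theta$ be a closed semipositive $(1,1)$-form on $X$ whose lift to a Galois cover has a potential with gradient bounded with respect to $\theta$. We prove that the logarithmic cotangent bundle of $X$ is big as soon as $\theta$ is positive at one point. Nothing is assumed about curvature, about the deck group, or about $\theta$ at infinity.

As an application, we show that $X$ has a nonzero logarithmic symmetric differential whenever $\theta\neq0$. This answers Esnault's question for these varieties, with no linearity hypothesis on the fundamental group.

## 1. Introduction

### 1.1. Main theorem

Let $\overline X$ be a smooth projective variety, $\Sigma$ a simple normal crossing divisor, and $X=\overline X\setminus\Sigma$. We ask which properties of a cover of $X$ force $\Omega_{\overline X}(\log\Sigma)$ to be big.

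The standard answer involves curvature. Brunebarbe, Klingler and Totaro [BKT13] proved that a compact Kähler manifold has big cotangent bundle if its bisectional curvature is nonpositive and its holomorphic sectional curvature is negative at one point. Logarithmic versions are due to Cadorel [Cad16] and Brunebarbe–Cadorel [BC20].

Gromov [Gro91] replaced curvature by a first order condition: a compact Kähler manifold is *Kähler hyperbolic* if its Kähler form has a bounded primitive on the universal cover. He deduced that the manifold is projective with big canonical bundle, and asked whether the cotangent bundle is ample. Products of curves show that it need not be (see [CY16, Question 2.9]), so the natural question is whether it is big. We prove this when the primitive comes from a potential.

**Definition 1.1.** A smooth closed semipositive $(1,1)$-form $\theta$ on $X$ is *$dd^c$-bounded* if there are a connected Galois cover $\pi:\widetilde X\to X$, a smooth real function $\rho$ on $\widetilde X$ and a constant $C$ such that
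$$dd^c\rho=\pi^*\theta,\qquad d\rho\wedge d^c\rho\le C\,\pi^*\theta .$$

**Theorem A.** *If $X$ carries a $dd^c$-bounded form which is positive definite at one point, then $\Omega_{\overline X}(\log\Sigma)$ is big.*

The condition of Definition 1.1 is stable under pullback. With Gromov's projectivity theorem, this gives the following.

**Corollary 1.2.** *Let $M$ be a Kähler manifold whose Kähler form has a global potential with bounded gradient.*

1. *If a compact Kähler manifold has $M$ as its universal cover, then it has big cotangent bundle. So does every resolution of each of its positive-dimensional subvarieties.*
2. *Let $\pi_1(X)$ act on $M$ by holomorphic isometries, not necessarily discretely. If the universal cover of $X$ has an equivariant, generically immersive holomorphic map to $M$, then $\Omega_{\overline X}(\log\Sigma)$ is big.*

The gradient bound cannot be relaxed to linear growth, as abelian varieties show.

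### 1.2. An application

Esnault asked whether a smooth projective variety with infinite fundamental group has a nonzero symmetric differential. The linear case was settled in [BKT13] for compact Kähler manifolds, and by Brotbek, Daskalopoulos, Deng and Mese for quasi-projective varieties.

**Theorem 1.3** ([BDDM22, Theorem B]). *If $\pi_1(X)$ has a finite-dimensional linear representation with infinite image, over any field, then $H^0(\overline X,\mathrm{Sym}^\ell\Omega_{\overline X}(\log\Sigma))\ne0$ for some $\ell\ge1$.*

Combining this with the proof of Theorem A, we obtain the following.

**Theorem B.** *If $X$ carries a nonzero $dd^c$-bounded form, then $H^0(\overline X,\mathrm{Sym}^\ell\Omega_{\overline X}(\log\Sigma))\ne0$ for some $\ell\ge1$.*

The hypothesis forces $\pi_1(X)$ to be infinite (Lemma 2.3). Our results fall short of the two general questions: we do not treat arbitrary infinite fundamental groups, nor bounded primitives that are not of the form $d^c\rho$.

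The proof takes place on $Z=(\widetilde X\times\widetilde X)/\Gamma$, where the deck group $\Gamma$ acts diagonally. The translates of $\rho$ define a plurisubharmonic function $v$ on $Z$, which may be degenerate. The new step is a Hardy inequality along the degenerate directions of $v$ (Proposition 3.1). It comes from applying the holomorphic splitting of $T_Z$, as a derivation, to a vanishing Monge–Ampère product. The inequality forces $L^2$ sections on $Z$ to have many jets along the diagonal.

The other ingredients have precedents.

- Functions on $Z$ were related to symmetric differentials on ball quotients by Adachi [Ada17] and Lee–Seo [LS20]. The space $Z$ is also used in [OAI26].
- Expanding $L^2$ sections along a compact subvariety of a cover is the method of Napier–Ramachandran [NR98].
- The comparison of envelopes with Bergman kernels follows Berman [Ber09]. The iteration in §4.2 follows Błocki [Bło93].
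- The strategy of §5 (close up the monodromy to a Lie group, then bound the volume of the leaves) goes back to Mok [Mok00]. A version of it appears in [OAI26].

### 1.3. Notation and convention

1. We put $n=\dim X\ge1$ and $N=2n$. We normalize $d^c$ by $dd^c=i\partial\bar\partial$, so that $du\wedge d^cu=i\partial u\wedge\bar\partial u$.
2. A vector bundle $E$ is *big* if $\mathcal O_{\mathbb P(E)}(1)$ is big. This holds if $\mathrm{Sym}^\ell E\otimes A^{-1}$ has a nonzero section for some $\ell$ and some ample $A$.
3. We fix $\theta,\widetilde X,\rho$ as in Definition 1.1, with deck group $\Gamma$. After rescaling, the constant there is $1$. We put $\rho_\gamma=\rho\circ\gamma$, and omit pullbacks by covering maps from the notation.

## 2. Preliminaries

### 2.1. Poincaré-type metrics

Let $\sigma=\prod\sigma_i$ be an equation of $\Sigma$, and let $L$ be an ample line bundle on $\overline X$ with a smooth positively curved metric. Choose norms with $|\sigma_i|$ small, and multiply the squared norm of $L$ by $\prod(-\log|\sigma_i|^2)\ge1$. The new curvature form $\omega$ is a Poincaré-type Kähler metric on $X$. It is complete, with finite volume and bounded curvature [Kob84].

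We also write $L$ and $\omega$ for the lifts to $Z$ of $L\boxtimes L$ and of the product metric. Since $(Z,\omega)$ is complete with bounded curvature, it has a smooth exhaustion function with bounded gradient and Hessian [Shi97]. Composing it with a slowly varying function gives the following.

**(E)** For every compact $F\subset Z$ and $k>0$, there is $\varphi_0\in C_c^\infty(Z)$ with $-k\le\varphi_0\le0$, $\varphi_0=-k$ on $F$, and $dd^c\varphi_0\ge-\omega/2$.

### 2.2. Plurisubharmonic functions

We use the following standard results.

**(P1)** *Richberg's regularization* [Dem, I.5.E]. Let $u$ be continuous with $dd^cu\ge\alpha$, where $\alpha$ is smooth and closed. For $\varepsilon>0$ there is a smooth $u^\varepsilon$ with $|u^\varepsilon-u|\le\varepsilon$ and $dd^cu^\varepsilon\ge\alpha-\varepsilon\omega$. Locally, $u^\varepsilon$ is a regularized maximum of convolutions of $u$, each modified by an arbitrarily $C^2$-small function. Its differential is therefore a convex combination of theirs.

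**(P2)** [BK07] On a relatively compact open set, a locally bounded $\omega$-psh function is a decreasing limit of smooth $(1+\varepsilon_\nu)\omega$-psh functions, with $\varepsilon_\nu\to0$.

**(P3)** *Bedford–Taylor theory* [GZ17]. Mixed Monge–Ampère products of locally bounded potentials put no mass on proper analytic subsets. They are continuous under uniform and decreasing limits, also after multiplication by a continuous function of the potentials.

**(P4)** [MM07] Let $E$ be a Hermitian line bundle on a complete Kähler manifold $(Z,\omega)$, with smooth curvature $\Theta\ge\omega/2$. Let $\beta_m=\sum|s_i|^2$ be the Bergman measure of the $L^2$ holomorphic sections of $K_Z\otimes E^m$. Then $\liminf m^{-N}\beta_m\ge c_N\Theta^N$ pointwise, with $c_N>0$.

We also need an easy case of a theorem of Di Nezza and Trapani [DNT21].

**Lemma 2.1.** *Let $\Theta$ be a smooth Kähler form on $Z$, and let $\varphi\le0$ be a bounded, compactly supported $\Theta$-psh function. For $0\le d\le N$,*
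$$\int_{\{\varphi<0\}}(\Theta+dd^c\varphi)^d\wedge\Theta^{N-d}\le\int_{\{\varphi<0\}}\Theta^N .$$

*Proof.* By Stokes' formula, the two measures have the same mass on a large compact set. It thus suffices to show that the first dominates the second on the closed set $\{\varphi=0\}$.

Let $z_0$ be a density point of this set, in a chart. The functions $\zeta\mapsto s^{-2}\varphi(z_0+s\zeta)$ are nonpositive, vanish at $0$, and have Laplacian uniformly bounded below. They are therefore precompact in $L^1_{\rm loc}$. As $s\to0$ they tend to $0$ in measure, hence in $L^1_{\rm loc}$. So the Hessians of the standard mollifications of $\varphi$ tend to $0$ at $z_0$. Now apply Fatou's lemma and (P3) on compact subsets of $\{\varphi=0\}$. ∎

### 2.3. The pluriharmonic functions attached to $\theta$

For $\gamma,\gamma'\in\Gamma$, the function $f_{\gamma,\gamma'}=\rho_\gamma-\rho_{\gamma'}$ is pluriharmonic on $\widetilde X$, and
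$$df_{\gamma,\gamma'}\wedge d^cf_{\gamma,\gamma'}\le4\theta.\tag{2.1}$$

**Lemma 2.2.** *The norms $|\partial f_{\gamma,\gamma'}|_\omega$ are uniformly bounded.*

*Proof.* Pull everything back by a holomorphic disk $\mathbb D\to\widetilde X$. For a cut-off function $g$ on $\mathbb D$,
$$\int g^2\theta=-2\int g\,dg\wedge d^c\rho\le2\Big(\int dg\wedge d^cg\Big)^{1/2}\Big(\int g^2\theta\Big)^{1/2}.\tag{2.2}$$
Hence the $\theta$-area of the disk of radius $1/2$ is bounded by an absolute constant. By (2.1) and harmonicity, so is the derivative of $f_{\gamma,\gamma'}$ at $0$. Finally, there is $c>0$ such that every tangent vector of $\omega$-length $c$ is the derivative at $0$ of some holomorphic disk. ∎

**Lemma 2.3.** *Let $\Gamma_1\subset\Gamma$ have finite index. Let $\widetilde X^\circ$ be the set where the holomorphic forms $\partial f_{\gamma,\gamma'}$, with $\gamma,\gamma'\in\Gamma_1$, have their maximal rank $r$. On $\widetilde X^\circ$, their common kernel is $\ker\theta$.*

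*Proof.* By (2.1), $\ker\theta$ is contained in the common kernel. For the converse, assume $r<n$. The common kernel defines a holomorphic foliation of $\widetilde X^\circ$. Put
$$\mu=\sup\ df_1\wedge d^cf_1\wedge\dots\wedge df_r\wedge d^cf_r,$$
where the $f_i$ range over the given functions. At each point these forms are proportional, so the supremum makes sense.

Locally, $\mu$ is the pullback of a continuous volume form on the space of leaves, so it is closed. By Lemma 2.2, $\mu\le C\omega^r$. Both $\mu$ and $d^c\rho\wedge\mu$ descend to $\widetilde X^\circ/\Gamma_1$. The computation (2.2) then gives
$$\int g^2\,\theta\wedge\mu\wedge\omega^{n-r-1}\le C\int|dg|^2\,\omega^n$$
for every compactly supported Lipschitz function $g$ on this quotient.

The manifold $\widetilde X/\Gamma_1$ is complete of finite volume, and proper analytic subsets have zero capacity. We may thus let $g\to1$ while the right-hand side tends to $0$. Hence $\theta$ vanishes on the leaves. Since $\theta\ge0$, their tangent spaces lie in $\ker\theta$. ∎

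In particular, $\theta\ne0$ implies that $\Gamma$ is infinite. If $\theta$ is positive at one point, then it is positive outside a proper analytic subset.

## 3. A Hardy inequality on the diagonal quotient

Write $(x,y)$ for the points of $\widetilde X\times\widetilde X$. The space $Z=(\widetilde X\times\widetilde X)/\Gamma$ is a connected cover of $X\times X$, and it contains a copy $\Delta\simeq X$ of the diagonal. Let $\theta_1,\theta_2$ be the two pullbacks of $\theta$, and put
$$\theta_Z=\theta_1+\theta_2,\qquad \alpha=\theta_1-\theta_2.$$

Define
$$u_\pm(x,y)=\sup_{\gamma\in\Gamma}\ \pm\big(\rho_\gamma(x)-\rho_\gamma(y)\big),\qquad v=u_++u_- .$$
By the gradient bound, these functions are finite and locally Lipschitz. They descend to $Z$. Since $u_\pm\mp(\rho(x)-\rho(y))$ is a supremum of pluriharmonic functions,
$$dd^cu_+\ge\alpha,\qquad dd^cu_-\ge-\alpha.$$
Thus $T=dd^cv$ is a closed positive current. We also have
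$$v(x,y)=\sup_{\gamma,\gamma'}\big(f_{\gamma,\gamma'}(x)-f_{\gamma,\gamma'}(y)\big).$$
So $v\ge0$, $v$ vanishes on $\Delta$, and $v$ is Lipschitz for $\omega$ by Lemma 2.2.

**Proposition 3.1.** *Suppose that $T^{j+1}=0$, where $0\le j<N$. Let $g\in C^1_c(Z)$ be real. Let $R$ be a product of $N-j-1$ smooth closed semipositive $(1,1)$-forms defined near $\operatorname{supp}g$. Then*
$$\int g^2\,\theta_Z\wedge T^j\wedge R\le C\int dg\wedge d^cg\wedge T^j\wedge R,$$
*where $C$ depends only on $n$.*

*Proof.* By symmetry, it suffices to prove the inequality with $\theta_1$ in place of $\theta_Z$.

*Step 1: Regularization.* Let $\partial_x$ be the part of $\partial$ in the first variable. Each function $w=\pm(\rho_\gamma(x)-\rho_\gamma(y))$ satisfies $i\partial_xw\wedge\overline{\partial_xw}\le\theta_1$. This is a Lipschitz condition in $x$, defined by a convex set of covectors. Up to an arbitrarily small error, it is preserved by suprema, small convolutions and convex combinations of differentials.

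By (P1) there are therefore smooth functions $u^\varepsilon_\pm$ near $\operatorname{supp}g$, converging uniformly to $u_\pm$, such that
$$dd^cu_\pm^\varepsilon\ge\pm\alpha-\varepsilon\omega,\qquad i\partial_xu^\varepsilon_\pm\wedge\overline{\partial_xu^\varepsilon_\pm}\le2\theta_1+\varepsilon\omega.\tag{3.1}$$
Put $v^\varepsilon=u_+^\varepsilon+u_-^\varepsilon$ and
$$P_\varepsilon=dd^cu^\varepsilon_+-\alpha+\varepsilon\omega,\qquad T_\varepsilon=dd^cv^\varepsilon+2\varepsilon\omega .$$
These are closed forms with $0\le P_\varepsilon\le T_\varepsilon$. By (P3), $T_\varepsilon^i\to T^i$ for every $i$. As $T^{j+1}=0$, the positive form $P_\varepsilon\wedge T_\varepsilon^j$ tends to $0$ in $L^1_{\rm loc}$.

*Step 2: A derivation.* Let $D$ be the degree zero derivation of the algebra of complex forms on $Z$ which fixes the $dx_i$ and kills functions, the $dy_i$, the $d\bar x_i$ and the $d\bar y_i$. It is induced by the holomorphic projection of $\Omega^1_Z$ onto its first summand. So it is globally defined, has order zero, and commutes with $\bar\partial$. In particular,
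$$D\alpha=\theta_1,\qquad D(dd^cw)=-i\,\bar\partial\partial_xw .$$

Expand $D(P_\varepsilon\wedge T_\varepsilon^j)$ by the Leibniz rule. We obtain
$$\theta_1\wedge T_\varepsilon^j=-i\,\bar\partial\Big(\partial_xu_+^\varepsilon\wedge T_\varepsilon^j+j\,\partial_xv^\varepsilon\wedge P_\varepsilon\wedge T_\varepsilon^{j-1}\Big)+E_\varepsilon,\tag{3.2}$$
where
$$E_\varepsilon=-D(P_\varepsilon\wedge T_\varepsilon^j)+\varepsilon\,D\omega\wedge\big(T_\varepsilon^j+2j\,P_\varepsilon\wedge T_\varepsilon^{j-1}\big).$$
The terms with a factor $j$ are absent if $j=0$. By Step 1, $E_\varepsilon\to0$ in $L^1_{\rm loc}$.

*Step 3: Integration.* Multiply (3.2) by $g^2R$ and integrate by parts. Apart from the error term, this gives two integrals of the form $\int g\,\bar\partial g\wedge\lambda\wedge Q$. In each, $Q$ is a positive form with $Q\le T_\varepsilon^j\wedge R$, and (3.1) gives $i\lambda\wedge\bar\lambda\le8\theta_1+4\varepsilon\omega$. By the Cauchy–Schwarz inequality,
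$$\int g^2\theta_1\wedge T_\varepsilon^j\wedge R\le C\Big(\int dg\wedge d^cg\wedge T_\varepsilon^j\wedge R\Big)^{1/2}\Big(\int g^2(\theta_1+\varepsilon\omega)\wedge T_\varepsilon^j\wedge R\Big)^{1/2}+o(1).$$
Let $\varepsilon\to0$, keeping $g$ and $R$ fixed. ∎

## 4. Jets along the diagonal and logarithmic symmetric differentials

### 4.1. Leading terms

For $m\ge1$, let $\mathcal H_m$ be the space of holomorphic sections $s$ of $K_Z\otimes L^m$ such that $\int_Z|s|^2e^{-cv}<\infty$ for some $c>0$. Put $M_m=K_{\overline X}\otimes L^m\otimes\mathcal O(N\Sigma)$. To $s\in\mathcal H_m$ we attach the section
$$\tilde s=\sigma(x)^N\sigma(y)^Ns$$
of the lift of $M_m\boxtimes M_m$.

If $s$ vanishes to order at least $\ell$ along $\Delta$, the term of degree $\ell$ of $\tilde s$ is a section of $\mathrm{Sym}^\ell\Omega_X\otimes M_m^2$ over $X$. Let $W_{\ell,m}$ be the space of these terms.

**Lemma 4.1.** *With respect to a smooth metric on $M_m$ over $\overline X$, every $s\in\mathcal H_m$ satisfies*
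$$|\tilde s|\le C_s\,e^{c_sv}.\tag{4.1}$$
*Moreover, $W_{\ell,m}\subset H^0(\overline X,\mathrm{Sym}^\ell\Omega_{\overline X}(\log\Sigma)\otimes M_m^2)$.*

*Proof.* Each point of $Z$ is the center of a coordinate polydisk of radius comparable to $|\sigma(x)\sigma(y)|$, on which $v$ has uniformly bounded oscillation. The mean value inequality gives (4.1).

Take local coordinates on $\overline X$ with $\Sigma=(z_1\cdots z_p=0)$. For small $z$ and $t$, put
$$y(z,t)=(z_1e^{t_1},\dots,z_pe^{t_p},\,z_{p+1}+t_{p+1},\dots,z_n+t_n).\tag{4.2}$$
For $z\notin\Sigma$, the map $(z,t)\mapsto(z,y(z,t))$ has a unique lift to $Z$ sending $(t=0)$ into $\Delta$. Its image lies at bounded distance from $\Delta$, so $v$ is bounded there.

By (4.1), the pullback of $\tilde s$ is bounded, and so it extends across $z_1\cdots z_p=0$. Along the diagonal, $t_i$ corresponds to $dz_i/z_i$ for $i\le p$ and to $dz_i$ for $i>p$. The second assertion follows. ∎

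### 4.2. The growth of the leading terms

**Proposition 4.2.** *If $\theta$ is positive at one point, then*
$$\sup_{\ell\ge0,\ m\ge1}\ \frac{\dim W_{\ell,m}}{m(\ell+m)^{N-2}}=\infty .$$

*Proof.* Suppose that the supremum is finite. Let $j\in\{0,\dots,N\}$ be maximal with $T^j\neq0$, and put $d=N-j$. By Lemma 2.3, $\theta_Z$ is positive outside a proper analytic subset. By (P3), there is a relatively compact open set $U\subset Z$ with
$$\int_U\theta_Z^d\wedge T^j>0 .$$
Fix $\chi\in C_c^\infty(Z)$ with $0\le\chi\le1$ and $\chi=1$ on $U$. Let $k\ge2$ be an integer. All constants $C$ below are independent of $k$.

*Step 1: Envelopes.* Let $w$ be continuous, with $|w-v|\le1$ and $k\,dd^cw\ge-\omega/4$. Put
$$a_w=\sup\{a\ \ \omega\text{-psh}\ :\ a\le k(w-\chi)\},\qquad\varphi_w=a_w-kw,\qquad\Theta_w=\omega+k\,dd^cw .$$
Take $\varphi_0$ as in (E), with $F=\operatorname{supp}\chi$. Then $kw+\varphi_0$ is a competitor. Hence $a_w$ is $\omega$-psh and
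$$\varphi_0\le\varphi_w\le-k\chi .$$
Thus $\varphi_w$ has compact support, takes values in $[-k,0]$, and equals $-k$ on $U$. We also have $|a_w-a_v|\le k\sup|w-v|$.

*Step 2: For smooth $w$, we have $\int_{\{\varphi_w<0\}}\Theta_w^N\le Ck^{N-1}$.*

Let $H_m\subset\mathcal H_m$ be the Hilbert space defined by the weight $e^{-mkw}$. Let $H_m'$ be the subspace of sections vanishing to order at least $\Lambda km$ along $\Delta$, where the integer $\Lambda$ is chosen below. Write the weighted Bergman measure as $\beta_m=\beta_m'+\beta''_m$, according to $H'_m$ and its orthogonal complement. By our assumption,
$$\int_Z\beta_m''=\operatorname{codim}H_m'\le\sum_{\ell<\Lambda km}\dim W_{\ell,m}\le C_\Lambda\, k^{N-1}m^N.\tag{4.3}$$

Put $b_m=m^{-1}\log(\beta'_m/\omega^N)$. The mean value inequality gives $\limsup b_m\le0$, locally uniformly. Fix a connected relatively compact open set $U'\supset\operatorname{supp}\chi$ and a point $p\in U'\cap\Delta$. For large $m$, the function $b_m/k+w$ is $C\omega$-psh on $U'$ (or identically $-\infty$). It is bounded above by $C$, and its Lelong number at $p$ is at least $\Lambda$.

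Among $C\omega$-psh functions on $U'$ bounded above by $C$, those whose supremum on $\operatorname{supp}\chi$ is at least $-2$ form a precompact family in $L^1_{\rm loc}$. Their Lelong numbers at $p$ are therefore bounded. So we can fix $\Lambda$, independently of $k$ and $w$, such that $b_m/k+w\le-2$ on $\operatorname{supp}\chi$. Since $w\ge-1$, we get $\limsup b_m\le-k\chi$ on $Z$.

It follows that $(\limsup b_m)^*+kw$ is a competitor for $a_w$, unless it is identically $-\infty$. In both cases $\limsup b_m\le\varphi_w$. Hence $\beta'_m\to0$ on $\{\varphi_w<0\}$. On this set, (P4) gives $\liminf m^{-N}\beta_m''\ge c_N\Theta_w^N$. Fatou's lemma and (4.3) prove the claim.

*Step 3: An upper bound.* Put $\varphi=\varphi_v$ and $Q=\omega+dd^ca_v$. By Step 2 and Lemma 2.1, for smooth $w$,
$$\int_{\{\varphi_w<0\}}(\omega+dd^ca_w)^d\wedge\Theta_w^j\le Ck^{N-1}.$$
Using (P1), let $w\to v$ uniformly. For $\varepsilon>0$, the open set $\{\varphi<-\varepsilon\}$ is eventually contained in $\{\varphi_w<0\}$. By (P3), the bound passes to the limit. As $\Theta_v\ge kT$, we obtain
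$$\int_{\{\varphi<0\}}Q^d\wedge T^j\le Ck^{d-1}.\tag{4.4}$$

*Step 4: A lower bound.* Put $t=\max(-\varphi-1,0)$. We claim that
$$\int t^{d+2}\,\theta_Z^d\wedge T^j\le C\int t^2\,Q^d\wedge T^j.\tag{4.5}$$
This is trivial if $d=0$, so assume $d\ge1$.

Near $\operatorname{supp}\varphi_0$, choose smooth $a_\nu\downarrow a_v$ as in (P2). Choose also smooth $w_\nu\to v$ uniformly, with $k\,dd^cw_\nu\ge-\omega$. Put
$$\psi_\nu=a_\nu-kw_\nu,\qquad t_\nu=\max(-\psi_\nu-1,0),\qquad Q_\nu=(1+\varepsilon_\nu)\omega+dd^ca_\nu\ge0 .$$
Then $dd^c\psi_\nu\le Q_\nu$. For large $\nu$, the function $t_\nu$ is supported in $\operatorname{supp}\varphi_0$.

For $1\le i\le d$, apply Proposition 3.1 with $g=t_\nu^{(i+2)/2}$ and $R=\theta_Z^{i-1}\wedge Q_\nu^{d-i}$, and integrate by parts:
$$\begin{aligned}\int t_\nu^{i+2}\,\theta_Z\wedge R\wedge T^j&\le C\int t_\nu^{i}\,d\psi_\nu\wedge d^c\psi_\nu\wedge R\wedge T^j\\&=\frac C{i+1}\int t_\nu^{i+1}\,dd^c\psi_\nu\wedge R\wedge T^j\\&\le C\int t_\nu^{i+1}\,Q_\nu\wedge R\wedge T^j .\end{aligned}$$
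Chaining these $d$ inequalities and letting $\nu\to\infty$ gives (4.5), by (P3).

Finally, $t=k-1$ on $U$, $t\le k$ everywhere, and $t=0$ outside $\{\varphi<0\}$. So (4.4) and (4.5) give
$$(k-1)^{d+2}\int_U\theta_Z^d\wedge T^j\le Ck^{d+1}.$$
This is impossible for large $k$. ∎

### 4.3. Proof of Theorem A

Choose a very ample line bundle $A$ on $\overline X$ such that $A\otimes L^{-2}$ and $A\otimes M_1^{-2}$ are very ample. Then $A^m\otimes M_m^{-2}$ is very ample for every $m\ge1$.

**Corollary 4.3.** *Assume that $\theta$ is positive at one point. Let $s_H\in H^0(\overline X,A)$ define a smooth divisor $H$. Then some $W_{\ell,m}$ with $\ell\ge1$ contains a nonzero element divisible by $s_H^m$.*

*Proof.* By Lemma 4.1, the number of conditions imposed by divisibility is at most
$$\sum_{i=0}^{m-1}h^0\big(H,\mathrm{Sym}^\ell\Omega_{\overline X}(\log\Sigma)\otimes M_m^2\otimes A^{-i}|_H\big)\le C\,m(\ell+m)^{N-2}.$$
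The inequality holds because $\mathbb P(\Omega_{\overline X}(\log\Sigma)|_H)$ has dimension $N-2$. Proposition 4.2 now provides the element. We have $\ell\ne0$ because $M_m^2\otimes A^{-m}$ is anti-ample. ∎

Dividing this element by $s_H^m$ gives a nonzero section of $\mathrm{Sym}^\ell\Omega_{\overline X}(\log\Sigma)$ twisted by an anti-ample line bundle. This proves Theorem A. ∎

## 5. Proof of Theorem B

Assume $\theta\ne0$. By Theorem 1.3, we may suppose that every finite-dimensional linear representation of $\Gamma$ has finite image.

Apply Lemma 2.3 with $\Gamma_1=\Gamma$. It shows that $\ker\theta$ defines a holomorphic foliation $\mathcal F$ of codimension $r\ge1$ on $X^\circ=\widetilde X^\circ/\Gamma$. The function $\rho$ is constant on the lifted leaves. We show that $\mathcal F$ is a fibration, and then apply §4 to its base.

### 5.1. The foliation is algebraic

Work in a chart at a point of $\Sigma$. Let $a_I$ be the coefficients of $\partial f_1\wedge\dots\wedge\partial f_r$ in a logarithmic frame, where the $f_i$ range over the $f_{\gamma,\gamma'}$. By Lemma 2.2, they are uniformly bounded. The functions $p_I=\log\sup|a_I|$ are therefore single valued and extend across $\Sigma$ as psh functions, unless they are identically $-\infty$.

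Fix $J$ with $p_J\not\equiv-\infty$. The Plücker coordinate $q=a_I/a_J$ does not depend on the $f_i$. It is meromorphic outside $\Sigma$, and $\log|q|=p_I-p_J$. Its polar divisor is dominated by $dd^cp_J$, so it extends across $\Sigma$ by Bishop's theorem.

Let $h$ be a local equation of this divisor. Then $hq$ is holomorphic outside $\Sigma$. For small $\varepsilon$, the function $|hq|^\varepsilon\le Ce^{-\varepsilon p_J}$ is locally integrable. By the mean value inequality, $hq$ grows at most like a power of $1/|\sigma|$, so it is meromorphic. Thus $\mathcal F$ is an algebraic foliation on $\overline X$.

### 5.2. The monodromy on the space of leaves is discrete

Fix $o\in\widetilde X$ and consider
$$F:\widetilde X\to\ell^\infty(\Gamma\times\Gamma),\qquad F(x)=\Big(\int_o^x\partial f_{\gamma,\gamma'}\Big)_{\gamma,\gamma'} .$$
This map is holomorphic and Lipschitz. It is equivariant for an affine isometric action of $\Gamma$. On $\widetilde X^\circ$, it is locally a submersion onto an $r$-dimensional submanifold.

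Let $Y$ be the space of the germs of these submanifolds. It is a connected complex manifold, Hausdorff by the identity theorem. The map $F|_{\widetilde X^\circ}$ factors as a surjective submersion onto $Y$ followed by an immersion.

The group $\Gamma$ acts on $Y$ and preserves the continuous Finsler metric induced by this immersion. Let $G$ be the closure of its image in the isometry group of $Y$. By the theorems of van Dantzig–van der Waerden and Bochner–Montgomery (see [Kob72]), $G$ is a Lie group acting properly by biholomorphisms.

**Lemma 5.1.** *The group $G$ is discrete.*

*Proof.* Let $G^0$ be its identity component. The kernel $\Gamma_1$ of the adjoint representation of $\Gamma$ on $\operatorname{Lie}G$ has finite index, and it centralizes $G^0$. Let $\delta\in\Gamma$ have image in $G^0$. Its conjugates $\delta'$ have only finitely many images in $G$.

*Step 1: $F\circ\delta-F$ is bounded.* The function $\max_{\delta'}\|F\circ\delta'-F\|$ is psh, Lipschitz and $\Gamma$-invariant. On $X$ it grows at most like $\log\log(1/|\sigma|)$. It therefore extends to a psh function on $\overline X$, and is constant.

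*Step 2: $F\circ\delta-F$ is constant.* Let $\mathcal N$ be the compact family of holomorphic functions on $\widetilde X$ that are bounded by $1$ and factor through $Y$ on $\widetilde X^\circ$. The function
$$\max_{\delta'}\ \max_{b\in\mathcal N}\ |b\circ\delta'-b|^2e^{|b|^2}$$
is bounded, psh and $\Gamma$-invariant, hence constant.

Suppose this constant is positive, and choose $b,\delta'$ attaining it at some point. By the maximum principle, $\log|b\circ\delta'-b|^2+|b|^2$ is constant. Then $dd^c|b|^2=0$, so $b$ is constant, which is absurd. Thus $\delta$ fixes every member of $\mathcal N$.

Let $F_i$ be a coordinate of $F$, and put $b=F_i\circ\delta-F_i$. By Step 1, $b$ is a multiple of a member of $\mathcal N$. Hence $F_i\circ\delta^l=F_i+lb$ for all $l$. These functions are uniformly Lipschitz, so $b$ is constant.

*Step 3: Conclusion.* By density, $F\circ g-F$ is constant on $Y$ for every $g\in G^0$. Let $V$ be the holomorphic vector field on $Y$ attached to an element of $\operatorname{Lie}G$. It is $\Gamma_1$-invariant, and each function $c(\gamma)=\partial f_{\gamma,1}(V)$ is constant.

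The identity $f_{\gamma\gamma',1}=f_{\gamma,1}\circ\gamma'+f_{\gamma',1}$ shows that $c$ is a homomorphism $\Gamma_1\to\mathbb C$. Evaluating at one point and using Lemma 2.2, we see that $c$ is bounded. Hence $c=0$ on $\Gamma_1$. By Lemma 2.3 applied to $\Gamma_1$, the forms $\partial f_{\gamma,1}$ with $\gamma\in\Gamma_1$ generically span $T^*Y$. So $V=0$, and $G^0$ is trivial. ∎

### 5.3. Descent to the base

By Lemma 5.1 there is a holomorphic map $X^\circ\to Y/G$ whose fibers are closed unions of leaves. The form $\mu$ from the proof of Lemma 2.3 comes from an invariant volume form on $Y$, and
$$\int_{X^\circ}\mu\wedge\omega^{n-r}\le C\int_X\omega^n<\infty .$$
By Fubini's theorem, almost every fiber has finite volume. Apply Bishop's theorem across $X\setminus X^\circ$ and then across $\Sigma$. It shows that the closure of such a fiber in $\overline X$ is algebraic.

So the algebraic foliation $\mathcal F$ has an algebraic leaf through almost every point. Since the Chow variety has countably many components, $\mathcal F$ is induced by a dominant rational map $g$ to a variety of dimension $r$, with connected general fibers.

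After shrinking, $g:X_0\to B$ is a smooth, topologically locally trivial fibration with connected fibers. Here $X_0\subset X$ is Zariski open, and $B=\overline B\setminus\Sigma_B$ with $\overline B$ smooth projective and $\Sigma_B$ simple normal crossing.

Let $\widetilde B\to B$ be the Galois cover whose group is the quotient of $\Gamma$ by the image of the fundamental group of a fiber. The map $\pi^{-1}(X_0)\to\widetilde B$ is a submersion with connected fibers, and $\rho$ is constant on them. Thus $\rho$ descends to $\widetilde B$. It defines a $dd^c$-bounded form on $B$, positive at a general point.

Apply §§3–4 to $B$. From now on $M_m$, $A$ and $W_{\ell,m}$ refer to $\overline B$. Over $X_0\times X_0$, the space $Z$ maps to the corresponding space $Z_B$, and $v_B$ pulls back to $v$. The map $g$ extends to a morphism $\overline X{}'\to\overline B$, where $\overline X\setminus\overline X{}'$ has codimension at least two.

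**Lemma 5.2.** *For $\tau\in W_{\ell,m}$, the pullback $g^*\tau$ is a regular section of $\mathrm{Sym}^\ell\Omega_{\overline X}(\log\Sigma)\otimes g^*M_m^2$ on $\overline X{}'$.*

*Proof.* Let $\tau$ be the leading term of $\tilde s$. Pull $\tilde s$ back to the chart (4.2) at a point of $\overline X{}'$. The pullback is defined outside a proper analytic subset. Since $v$ is bounded on this chart, the estimate (4.1) on $Z_B$ shows that the pullback is bounded. It therefore extends holomorphically, and its term of degree $\ell$ in $t$ is $g^*\tau$. ∎

Choose a smooth $H\in|A|$ such that $g^*H$ contains no divisorial component of $\overline X\setminus X_0$. By Corollary 4.3, there is a nonzero $\tau=s_H^m\tau'$ in some $W_{\ell,m}$, with $\ell\ge1$.

The section $g^*\tau'$ is regular on $X_0$, because $\tau'$ is regular on $B$. At the generic point of every divisor outside $X_0$, the section $g^*s_H$ is a unit, so $g^*\tau'$ is regular there by Lemma 5.2. Hence
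$$0\neq g^*\tau'\in H^0\big(\overline X{}',\ \mathrm{Sym}^\ell\Omega_{\overline X}(\log\Sigma)\otimes g^*(M_m^2\otimes A^{-m})\big).$$
Multiply by the pullback of a nonzero section of $A^m\otimes M_m^{-2}$, and extend to $\overline X$ by Hartogs' theorem. The result is a nonzero element of $H^0(\overline X,\mathrm{Sym}^\ell\Omega_{\overline X}(\log\Sigma))$. This proves Theorem B. ∎
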